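\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{hyp}{Assumption}

\title[Non-coexistence for competing growth]{Non-coexistence for competing growth in the continuum, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the continuum version of the two-type Richardson model, two infections compete for $\Rd$ by means of spherical outbursts. We prove that, for every $d\ge2$ and every pair of distinct rates, one of the two infections almost surely stays bounded, as conjectured by Deijfen, H\"aggstr\"om and Bagley. The radius of the losing infection has a stretched exponential tail. The proof also gives the H\"aggstr\"om--Pemantle conjecture on $\Zd$, conditionally on a quantitative form of either strict convexity or smoothness of the asymptotic shape.
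\end{abstract}

\maketitle

\section{Introduction}

H\"aggstr\"om and Pemantle~\cite{HP98} introduced a model where two infections compete for the sites of $\Zd$, and conjectured that both can grow forever only when their rates are equal. Deijfen, H\"aggstr\"om and Bagley~\cite{DHB} built an isotropic version on $\Rd$ and made the same conjecture for it. Amir, Elboim and Kozma~\cite{AEK} recently settled the case of $\mathbb Z^2$. This paper settles the case of $\Rd$, for all $d\ge2$.

Fix $\lambda>1$ and a positive random variable $\rho$. At time $t$, the weak type occupies a set $W_t$ and the strong type a disjoint set $S_t$. The initial sets are bounded Borel sets with non-empty interior. The dynamics is the following:
\begin{itemize}
\item outbursts occur at rate $1$ per unit volume in $W_t$, and at rate $\lambda$ per unit volume in $S_t$;
\item an outburst at $x$ gives the type of $x$ to the uninfected points of a Euclidean ball centred at $x$, whose radius is an independent copy of $\rho$.
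\end{itemize}
An infected point keeps its type forever. Write $W_\infty$ and $S_\infty$ for the final territories, and $\rad(V)=\sup_{x\in V}\|x\|_2$. \emph{Coexistence} is the event that both territories are unbounded. Our condition on the radii is that of~\cite{DHB}.

\begin{hyp}[M]
There is $\theta>0$ such that $\E[e^{\theta\rho}]<\infty$.
\end{hyp}

\begin{theorem}\label{main}
Let $d\ge2$ and $\lambda>1$, and suppose that $(M)$ holds. There exist $C,c>0$ such that
\begin{equation}\label{tail}
\forall r\ge1\qquad \P\big(\rad(W_\infty)>r,\ \rad(S_\infty)>r\big)\le C\exp(-r^c).
\end{equation}
In particular, coexistence has probability zero.
\end{theorem}

In the lattice model, $W_0$ and $S_0$ are finite and non-empty. An uninfected site becomes weak at rate $1$ per weak neighbour, and strong at rate $\lambda$ per strong neighbour. The asymptotic shape of the one-type process is the unit ball of a norm $\mu$, about which little is known, and we need a hypothesis on it. For a norm $\nu$, let
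$$\omega_\nu(\epsilon)=\sup\{\nu(v-v'):\ \nu(v)\le1+\epsilon,\ \nu(v')\le1+\epsilon,\ \nu(v+v')\ge2-2\epsilon\}.$$

\begin{hyp}[R]
We have $\sum_{k\ge1}\omega_\nu(2^{-k})<\infty$ either for $\nu=\mu$ or for the dual norm $\nu=\mu^*$.
\end{hyp}

The first alternative holds if the shape is uniformly curved in the sense of Newman~\cite{Newman}, and the second if its boundary is of class $C^{1,\alpha}$ for some $\alpha>0$. A Euclidean norm has $\omega_\nu(\epsilon)\le4\sqrt\epsilon$, so $(R)$ is automatic in the continuum.

\begin{theorem}\label{lattice}
Let $d\ge2$ and $\lambda>1$. If the norm of the Richardson model on $\Zd$ satisfies $(R)$, then the two-type Richardson model on $\Zd$ satisfies~\eqref{tail}.
\end{theorem}

We do not prove $(R)$ on $\Zd$, so the lattice conjecture for $d\ge3$ is obtained only conditionally. Theorem~\ref{main} rests on no unproved hypothesis.

For equal rates, coexistence has positive probability from suitable initial sets. On the lattice this is due to H\"aggstr\"om and Pemantle~\cite{HP98} for $d=2$, and to Garet and Marchand~\cite{GM05} and Hoffman~\cite{Hoffman} in general. In the continuum it is due to Deijfen and H\"aggstr\"om~\cite{DH} and Gou\'er\'e~\cite{Gouere}. For unequal rates, coexistence was excluded for all but countably many $\lambda$, in~\cite{HP00} on $\Zd$ and in~\cite{DHB} on $\Rd$; that method does not decide any given value of $\lambda$. Garet and Marchand~\cite{GM08} showed that the two types cannot both have positive density, and Ahlberg, Deijfen and Hoffman~\cite{ADH} treated the half-plane. The theorem of~\cite{AEK} is unconditional on $\mathbb Z^2$, and we do not use it. To our knowledge, no given $\lambda>1$ had been handled on $\Rd$, nor on $\Zd$ with $d\ge3$, even under a curvature hypothesis.

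The strong type wins once it has a large enough lead. The difficulty is that it might live forever at the bottom of creases of the front, where a local stroke of luck gives it no lasting advantage. We rule this out with the scheme that Garet and Marchand~\cite{GM} used for the large deviations of the contact process. Following Grimmett and Kesten~\cite{GK}, they call a space-time box good when the growth from \emph{all} its points obeys the shape theorem, and they bound the number of bad boxes along \emph{every} infection path. They also use a restart procedure to turn a fixed chance of success into a tail estimate. We apply the first argument at all scales at once, and find that a surviving strong lineage is often at the tip of an uninfected cone. From such a place, a burst of bounded size lets the strong type run away with probability bounded below. The restart procedure then gives~\eqref{tail}.

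Two other ideas are borrowed. The cones come from Newman's straightness argument for geodesics~\cite{Newman}, applied near their endpoint; see~\cite{DGLS} for a related use. The passage from a lead to an encirclement follows~\cite{HP00}.

Section~2 constructs both models and collects one-type estimates. Section~3 reduces Theorems~\ref{main} and~\ref{lattice} to the existence of a lead, Theorem~\ref{lead}, which is proved in Section~4. Section~5 comments on the order of the tail.

\section{Preliminaries}

The two models are treated together. The positive constants $c,C$ may change from line to line. Unless otherwise stated, they depend only on $d$, $\lambda$, the law of $\rho$ and the initial sets.

\subsection{Definition of the models}

\subsubsection*{Graphical construction}
Space is $\Rd$ with Lebesgue measure or $\Zd$ with counting measure, both denoted by $\vol$. An \emph{outburst} $(x,s,\Delta)$ has a centre $x$, a time $s>0$ and a range $x+\Delta$. On $\Rd$, $\Delta$ is the closed Euclidean ball of radius $\rho$. On $\Zd$, $\Delta$ consists of $0$ and one uniformly chosen neighbour of $0$, and we put $\rho=1$; this divides both rates by $2d$.

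Take two independent Poisson processes of outbursts: the \emph{common} ones, with space-time intensity $1$, and the \emph{extra} ones, with intensity $\lambda-1$. The weak type uses the common outbursts and the strong type uses all outbursts. Let $(\F_t)$ be the natural filtration.

A \emph{chain} is a finite sequence of outbursts $(x_k,s_k,\Delta_k)$ with increasing times and $x_{k+1}\in x_k+\Delta_k$. It \emph{starts} at $x_1$ and \emph{reaches} the points of its last range. Its \emph{length} is $\sum_k(1+\rho_k)$, where the $\rho_k$ are the radii. Let $J^{V,a}_t$ be the union of $V$ and of the points reached by chains that start in $V$ and have their times in $(a,t]$. Define $I^{V,a}_t$ in the same way with common outbursts only. With $Z_t=W_t\cup S_t$ and $I_t=I_t^{Z_0,0}$, we have
$$W_t\subset I_t\subset Z_t\subset J_t^{Z_0,0}.$$
An infected point outside $I_t$ is thus strong, and induction along a chain gives
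\begin{equation}\label{free}
\big(V\subset S_a\ \text{ and }\ J^{V,a}_b\cap I_b=\varnothing\big)\ \Longrightarrow\ J^{V,a}_b\subset S_b.
\end{equation}

By the shape theorem (\cite{Richardson} on $\Zd$, \cite{Deijfen,DHB} on $\Rd$), $I_t/t$ converges to the unit ball of a norm $\mu$, which on $\Rd$ is a multiple of $\|\cdot\|_2$. We write $|x|=\mu(x)$. Distances and the closed balls $B(x,r)$ refer to this norm, and $B(x,r)=\varnothing$ if $r<0$.

\subsubsection*{Cells, lineages and anchors}
An outburst is \emph{large} if its radius is at least $\rho_0$, and \emph{small} otherwise. The constant $\rho_0\in(0,1]$ is chosen in Lemma~\ref{rough}, with $\P(\rho\ge\rho_0)>0$. On $\Rd$, the \emph{cells} are the cubes of a fixed grid, of Euclidean diameter $\rho_0$. On $\Zd$ they are the single sites, and the cell of a point of $\Rd$ is a nearest site. The centre of a cell $Q$ is denoted by $q$. A large outburst covers the cell of its centre.

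The \emph{lineage} of a point $z$, for the process $(Z_t)$ or for $(I_t)$, is the chain obtained by taking the outburst that first infected $z$, then the one that first infected its centre, and so on back to $Z_0$. Its \emph{position} at time $s$ is the centre of its first outburst after $s$, or $z$ if there is none. This position is already infected at time $s$.

The \emph{anchor} of $z$ is the pair $(Q,a_0)$, where $a_0$ is the time of the last large outburst of the lineage and $Q$ is the cell of its centre. If there is no such outburst, take $a_0=0$ and a fixed cell $Q\subset Z_0$, which exists when $\rho_0$ is small. In both cases $Q$ is entirely infected at time $a_0$. Anchors are needed only because the radii may be arbitrarily small.

\subsection{Estimates for the one-type process}

\begin{lemma}\label{rough}
One can choose $c_0\in(0,1]$, $C_0$ and $\rho_0$ so that, for each cell $Q$ and each $\ell\ge1$, the following hold for all $t\ge0$ with probability at least $1-Ce^{-c\ell}$:
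\begin{enumerate}
\item[(i)] $B(q,c_0t-\ell)\subset I^{Q,0}_t$;
\item[(ii)] every chain that starts in $Q$ and has its times in $(0,t]$ has length at most $C_0t+\ell$;
\item[(iii)] if all outbursts of such a chain except the first are small, it only reaches points of $B(q,c_0t/2+\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an auxiliary grid, not depending on $\rho_0$, such that an outburst centred in one of its cubes covers a given adjacent cube with positive probability. After an exponential waiting time, the process started from $Q$ has covered a nearby cube. The further time needed to cover a cube at distance $D$ is dominated by a sum of $C(1+D)$ independent exponential variables, where neither $C$ nor their rate depends on $\rho_0$. Chernoff's bound and a sum over the cubes give (i), with $c_0$ independent of $\rho_0$.

For $\phi\ge0$, Mecke's formula shows that the sum of $\prod_k\phi(\rho_k)$ over the chains in (ii) with $m$ outbursts has expectation
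$$\vol(Q)\,\frac{(\lambda t)^m}{m!}\,\E[\vol(\Delta)\phi(\rho)]^{m-1}\,\E[\phi(\rho)].$$
Take $\phi(\rho)=e^{\theta(1+\rho)}$ with $\theta$ small, sum over $m$, and use Markov's inequality at integer times. This gives (ii). For the chains in (iii) and $\phi(\rho)=e^{\theta\rho}$, the expected sum is at most $C(1+t)^2e^{\lambda\beta t}$, where $\beta=\E[\vol(\Delta)e^{\theta\rho};\rho<\rho_0]$. As $\beta\to0$ when $\rho_0\to0$, (iii) follows in the same way.
\end{proof}

On $\Zd$, the next estimate follows from the results of Kesten~\cite{Kesten} and Alexander~\cite{Alexander}. We give a proof that includes the continuum. It uses a martingale in time, as in~\cite{Aldous}, and exploits isotropy in the manner of~\cite{HN}.

\begin{prop}\label{moderate}
For each cell $Q$ and each $r\ge1$, with probability at least $1-C\exp(-r^c)$,
$$\forall t\in[0,r]\qquad B(q,t-r^{2/3})\subset I^{Q,0}_t\subset B(q,t+r^{2/3}).$$
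\end{prop}

\begin{proof}
We may take $r$ large. Put $\ell=r^{1/20}$ and $Y_t=I_t^{Q,0}$. Let $\mathcal R$ be the event that the conclusions of Lemma~\ref{rough} hold for all cells meeting $B(q,r^2)$ and all integer starting times up to $r^2$. Then $\P(\mathcal R^c)\le Ce^{-c\ell}$.

On $\mathcal R$, let $t\le r^{3/2}$ and let $z\in Y_t$ have anchor $(Q',t-u)$. Then $|z-q'|\le c_0u/2+C\ell$ and $B(q',c_0u-C\ell)\subset Y_t$. So either the cell of $z$ is covered, or $u\le C\ell$. In both cases,
\begin{equation}\label{near}
z\text{ is within distance $C\ell$ of a cell contained in }Y_t.
\end{equation}
In particular, on $\mathcal R$, a cell touched before time $r^{3/2}$ is covered at most $C\ell$ later.

\smallskip\noindent\emph{Concentration.}
Let $P$ be a cell at distance $O(r)$ from $Q$, and $T_P$ the time at which $Y$ covers it. Let $g(V)$ be the expected time for $I^{V,0}$ to cover $P$. Then
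$$\E[T_P\mid\F_k]=T_P\wedge k+g(Y_k).$$
The function $g$ is non-increasing, so the increments of this martingale are bounded by $1+g(Q)\le Cr$. By the strong Markov property, $g(V)-g(V')$ is at most the expected time for $I^{V,0}$ to cover $V'$.

On $\mathcal R$ we have $T_P\le Cr$. Moreover, for $k\le Cr$, (ii) and~\eqref{near} show that $Y_{k+1}$ lies in the union of at most $Cr^{2d}$ balls of radius $C\ell$, centred at cells contained in $Y_k$. By (i), the expected time to cover such a union from $Y_k$ is at most $C\ell$. So on $\mathcal R$ the increments are bounded by $C\ell$.

Truncate the first $Cr$ increments at this level and centre them again. The total centring has $L^1$ norm at most $Cr^2\P(\mathcal R^c)$. The inequalities of Azuma and Markov then give
\begin{equation}\label{conc}
\P\big(|T_P-\E T_P|>r^{3/5}\big)\le C\exp(-r^c).
\end{equation}

\smallskip\noindent\emph{The mean.}
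We claim that, with $p$ the centre of $P$,
\begin{equation}\label{mean}
\big|\E T_P-\mu(p-q)\big|\le Cr^{3/5}.
\end{equation}
On $\Zd$, Alexander's theorem~\cite{Alexander} bounds the left side by $Cr^{1/2}\log r$.

On $\Rd$, let $h(u)$ be the expected time for the process started from a Euclidean unit ball to cover another one at Euclidean distance $u$. The function $h$ is subadditive. Also $|h(u)-h(u')|\le C(1+|u-u'|)$ and $|\E T_P-h(\|p-q\|_2)|\le C$.

Apply~\eqref{conc} to all pairs of cells in $B(q,Cr)$ and all integer starting times up to $Cr$. With high probability, no chain in this space-time region travels a Euclidean distance $r-C\ell$ in time less than $h(r)-2r^{3/5}$. Indeed, its radii are $O(\ell)$, so it would touch a cell at distance $r+O(\ell)$, and that cell would be covered $C\ell$ later. A chain from $Q$ to a cell at Euclidean distance $2r$ splits into two chains that each travel at least $r-C\ell$. With~\eqref{conc} again, this gives
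$$h(2r)\ge2h(r)-Cr^{3/5}.$$
Let $\alpha=\lim h(u)/u$, so that $\mu=\alpha\|\cdot\|_2$. Iterating the last inequality gives $h(r)\le\alpha r+Cr^{3/5}$, and subadditivity gives $h(r)\ge\alpha r$. This proves~\eqref{mean}.

\smallskip
By~\eqref{conc} and~\eqref{mean}, with the required probability, each cell $P$ in $B(q,Cr)$ is first touched and then covered at times $|p-q|+O(r^{3/5})$. By (ii), no other cell is touched before time $r$.
\end{proof}

\subsection{Good events}

\begin{defi}
Let $Q$ be a cell, $a\ge0$ an integer and $r\ge1$. The pair $(Q,a)$ is \emph{$r$-good} if, for all $t\in[0,r]$,
\begin{gather*}
B(q,t-r^{3/4})\subset I^{Q,a}_{a+t}\subset B(q,t+r^{3/4}),\\
B(q,\lambda t-r^{3/4})\subset J^{Q,a}_{a+t}\subset B(q,\lambda t+r^{3/4}),
\end{gather*}
and the chains that start in $Q$ with times in $(a,a+t]$ satisfy {\rm(ii)} and {\rm(iii)} with $\ell=r^{3/4}$.

A point $(x,s)$ is \emph{$r$-clean} if all pairs $(Q,a)$ with $|q-x|\le r$ and $|a-s|\le r$ are $r$-good. For $K\ge1$, it is \emph{$K$-regular} if it is $r$-clean for every power of two $r\ge K$.
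\end{defi}

Whether $(Q,a)$ is $r$-good depends only on the outbursts in $(a,a+r]$. Since $J$ has the law of $I$ run at speed $\lambda$, the previous subsection gives
\begin{equation}\label{good}
\P\big((Q,a)\text{ is not $r$-good}\big)\le C\exp(-r^c).
\end{equation}

\begin{lemma}\label{speeds}
Let $(x,s)$ be $K$-regular and $D\ge K$. Let $0\le a\le b$ be within $D$ of~$s$.
\begin{enumerate}
\item[(U)] Suppose that a chain with times in $(a,b]$ starts at $z$ and reaches $y$, and that $y$ or $z$ is in $B(x,D)$. Then its length is at most $CD$, and
$$|y-z|\le\lambda(b-a)+CD^{3/4}.$$
For a chain of common outbursts, $\lambda$ can be replaced by $1$.
\item[(L)] Suppose that $y,z\in B(x,D)$, that $z\in I_a$, and that $y\notin I_t$ for all $t<b$. Then
$$|y-z|\ge b-a-CD^{3/4}.$$
The same holds with $Z$ in place of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (U), cleanness at a scale of order $D+|y-z|$ gives $|y-z|\le2\lambda D+C(D+|y-z|)^{3/4}$. Hence $|y-z|\le CD$, and cleanness at a scale of order $D$ gives the claim.

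For (L), let $(Q,a-u)$ be the anchor of $z$, and put $D'=D+u+|z-q|$. Cleanness at a scale of order $D'$ gives
$$|z-q|\le u/2+CD'^{3/4},\qquad |y-q|\ge b-a+u-CD'^{3/4}.$$
The first bound shows that $D'\le C(D+u)$. Subtracting it from the second,
$$|y-z|\ge b-a+u/2-C(D+u)^{3/4}\ge b-a-CD^{3/4}.\qedhere$$
\end{proof}

\subsection{An abstract restart lemma}

The following variant of the restart procedure of~\cite{GM} allows the opportunities to be random.

\begin{lemma}\label{restart}
Let $(\mathcal G_j)$ be a filtration and $\kappa>0$. Consider finitely many events $A_j,B_j\in\mathcal G_{j+1}$ with $\P(B_j\mid\mathcal G_j)\ge\kappa\,\P(A_j\mid\mathcal G_j)$. The probability that at least $k$ of the $A_j$ occur, and none of the $B_j$, is at most $(1+\kappa)^{-k}$.
\end{lemma}

\begin{proof}
We have $(1+\kappa\1_{A_j})\1_{B_j^c}\le1+\kappa\1_{A_j}-\1_{B_j}$. The partial products of the left sides therefore form a supermartingale, and Markov's inequality concludes.
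\end{proof}

\section{From a lead to an encirclement}

From now on $(R)$ is in force, $n$ is a large integer, and
$$\delta=\min\Big(\frac12,\frac{\lambda-1}4\Big),\qquad \sigma=1+2\delta<\lambda,\qquad N=\lfloor n^{4/5}\rfloor.$$
Say that the strong type \emph{leads} at an integer time $a$ if there is a cell $Q\subset S_a$ with $|q|\ge a+\delta N/2$. The heart of the paper is the following result.

\begin{theorem}\label{lead}
With probability at least $1-C\exp(-n^c)$, either $S_\infty=S_{3n}$, or the strong type leads at some integer time $a\le3n$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{lattice} from Theorem~\ref{lead}]
By~\eqref{good}, the point $(0,0)$ is $n$-regular with probability at least $1-C\exp(-n^c)$. We work on this event. By (U), $S_{3n}\subset B(0,Cn)$. So it suffices to show that a lead at a time $a\le3n$, with cell $Q$, forces $W_\infty\subset B(0,Cn)$.

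Put $R(t)=|q|+(1+\delta)(t-a)$. Consider the curves $\zeta(t)=R(t)\vartheta(t)$, $t\ge a$, where $\vartheta$ starts at $q/|q|$ and moves on the unit sphere of $\mu$ with speed at most $\delta/R(t)$. They have speed at most $\sigma$, and $|\zeta(t)|\ge t+\delta N/2$. Since $d\ge2$, the sphere has finite intrinsic diameter. Since $|q|\le Cn$, there is a constant $C_1\ge3$ such that $\int_a^b\delta\,dt/R(t)$ exceeds this diameter for $b=C_1n$. Thus every point of the shell
$$\Sigma=\{x:\ R(b)\le|x|\le R(2b)\}$$
lies on one of these curves, at a time at most $2b$.

Let $h=\lfloor\delta N/(16\lambda)\rfloor$, which is much larger than $n^{3/4}$. Suppose that the cell $P$ of $\zeta(t)$ is strong at an integer time $t\le2b$. By regularity,
$$B(\zeta(t),\sigma h+C)\subset J^{P,t}_{t+h}\subset B(\zeta(t),2\lambda h),\qquad I_{t+h}\subset B(0,t+2h).$$
As $|\zeta(t)|\ge t+8\lambda h$, \eqref{free} shows that $J^{P,t}_{t+h}$ is strong at time $t+h$. This set contains the cells of $\zeta([t,t+h])$. By induction, $\Sigma\subset S_\infty$.

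If the weak type ever leaves $B(0,R(b))$, it does so by an outburst that is centred in this ball and infects a new point beyond $\Sigma$. Let $t$ be its time. By (U), its range is within $C(n+t)^{3/4}$ of its centre. The shell has width at least $n$, so $t\ge cn^{4/3}$. But then the range lies in $B(0,Ct^{3/4})$, which by regularity is contained in $I_{t-1}$. The outburst infects nothing new, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{lead}}

\subsection{Regular points along a lineage}

\begin{lemma}\label{many}
There is a constant $K$ such that the following holds with probability at least $1-C\exp(-n^c)$. For every lineage, with positions $\pi(\cdot)$, the point $(\pi(s),s)$ is $K$-regular for at least $n/2$ integers $s\in[n,2n]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{rough}(ii), we may assume that every lineage has total variation at most $Cn$ on $[0,2n]$. By~\eqref{good}, we may also assume that all points of $B(0,Cn)\times[0,2n]$ are $\sqrt n$-regular.

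Let $r\in[K,\sqrt n)$ be a power of two, and put $\epsilon_r=(\log r)^{-2}$. Cover the integers of $[n,2n]$ by $m$ consecutive intervals of $r$ integers, with $\sqrt n\le m\le2n/r$. Given a lineage, call an interval \emph{bad} if $(\pi(s),s)$ is not $r$-clean for one of its times $s$.

Suppose that some lineage has at least $\epsilon_rm$ bad intervals. Select $k=\lceil\epsilon_rm/5\rceil$ of them, with indices congruent modulo $5$. For each one, record its index and the cube of a grid of mesh $r$ that contains the offending position. There are at most $2^m$ choices of indices. The distances between successive recorded cubes add up to at most $Cm$ grid units, so there are at most $C^m$ possible records.

Fix a record. For each of its $k$ space-time boxes, consider the event that the box contains a point that is not $r$-clean. These events depend on disjoint time intervals and are therefore independent. By~\eqref{good}, each has probability at most $\exp(-r^c)$ if $K$ is large. So the probability that some lineage has $\epsilon_rm$ bad intervals or more is at most
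$$C^m\exp(-\epsilon_r\,m\,r^c/5)\le e^{-m}\le e^{-\sqrt n},$$
again if $K$ is large. Sum this over the $O(\log n)$ values of $r$. Outside the resulting event, every lineage has at most $2n\sum_r\epsilon_r$ non-regular integer times in $[n,2n]$. The sum runs over powers of two $r\ge K$, so it is less than $1/4$ for large $K$.
\end{proof}

We fix this $K$. The constant $L\ge K$ below is large, and $n$ is large in terms of $L$.

\subsection{The front near a regular point}

Let $s\in[n,2n]$ be an integer. A point $y$ is \emph{exposed} at time $s$ if $|y|\ge s-\delta N/4$ and if, with $e=y/|y|$,
\begin{equation}\label{exposed}
\forall t\in[0,N]\quad\forall w\in I_s\qquad |y+\sigma te-w|\ge t+\delta(t+L).
\end{equation}
This property depends only on $\F_s$. It says that a traveller who leaves $y$ radially at speed $\sigma$ stays well ahead of anything that leaves $I_s$ at speed $1$.

\begin{lemma}\label{cone}
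Suppose that $(x,s)$ is $K$-regular, that $|y-x|\le4\lambda L$, and that $y\notin I_{s+L}$. If $L$ is large enough, then $y$ is exposed at time $s$.
\end{lemma}

\begin{proof}
If $|y|\le s$, then (L) with $z\in Z_0$ gives $|y|\ge s-Cn^{3/4}$. So in all cases $|y|\ge s-\delta N/4$.

Put $\eta=\delta/2$. Since $(1-\eta)\sigma\ge1+\delta$ and $1-\eta\ge\delta$, it suffices to rule out the existence of $r\in[0,\sigma N]$ and $w\in I_s$ with
\begin{equation}\label{ahead}
|y+re-w|<(1-\eta)R,\qquad\text{where }R=r+L.
\end{equation}
Suppose they exist. Then $|w-y|\le2R$. Let $b\le s$ be the time at which $w$ enters the process $I$. By (L), $s+L-b\le2R+C(R+s-b)^{3/4}$. Hence $s-b\le CR$, and $b\ge n/2$.

For $u\in[R,b]$, let $\gamma(u)\in I_{b-u}$ be the position at time $b-u$ of the lineage of $w$ for the process $I$. Its mean velocity from then on is
$$v(u)=\frac{w-\gamma(u)}u.$$
By (U) and (L) with $D=Cu$, we have $\big||v(u)|-1\big|\le Cu^{-1/4}$. If $2u\le b$, then (U) also gives
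\begin{equation}\label{halves}
2v(2u)=v(u)+v',\qquad\text{with }\ |v'|=\frac{|\gamma(u)-\gamma(2u)|}u\le1+Cu^{-1/4}.
\end{equation}
Finally $\gamma(b)\in Z_0$, so $b\,v(b)=y+O(N)$, and $v(b)=e+o(1)$ as $n\to\infty$.

We now find $u\in[R,CR]$ such that
\begin{equation}\label{short}
|y-\gamma(u)|\le u+L-\eta R/2+CR^{3/4}.
\end{equation}
We look for it among the numbers $2^{-j}b$.

\smallskip\noindent\emph{Case 1: $(R)$ holds for $\mu$.}
By~\eqref{halves}, $|v(u)-v(2u)|\le\omega_\mu(Cu^{-1/4})$. Summing over scales, for every $u=2^{-j}b\ge R$,
$$|v(u)-e|\le o(1)+\sum_{i\ge0}\omega_\mu\big(C(2^iL)^{-1/4}\big)\le\eta/4,$$
if $L$ is large. Take $u\in[R,2R)$. Then
$$y-\gamma(u)=(y+re-w)+(u-r)e+u\,(v(u)-e).$$
By~\eqref{ahead}, the norm of this vector is at most $(1-\eta)R+u-r+\eta R/2$, which gives~\eqref{short}.

\smallskip\noindent\emph{Case 2: $(R)$ holds for $\mu^*$.}
Then $\mu^*$ is strictly convex, so $\mu$ is $C^1$ away from $0$. Let $p_u$ be its differential at $v(u)$. Applying $p_{2u}$ to~\eqref{halves} gives $p_{2u}(v(u))\ge1-Cu^{-1/4}$. Hence $\mu^*(p_u+p_{2u})\ge2-Cu^{-1/4}$, and so $\mu^*(p_u-p_{2u})\le\omega_{\mu^*}(Cu^{-1/4})$. Since $p_b(e)=1-o(1)$, summing over scales gives $p_u(e)\ge1-\eta/4$ for every $u=2^{-j}b\ge R$, if $L$ is large. With~\eqref{ahead},
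$$p_u(y-w)\le(1-\eta)R-(1-\eta/4)r\le L-3\eta R/4.$$
The differential of $\mu$ is uniformly continuous near the unit sphere, and $|y-w|\le2R$. So there is $A\ge1$, depending only on $\mu$ and $\eta$, such that for $u\in[AR,2AR)$,
$$|y-\gamma(u)|=|u\,v(u)+(y-w)|\le u|v(u)|+p_u(y-w)+\eta R/4.$$
This gives~\eqref{short} again.

\smallskip
On the other hand, $\gamma(u)\in I_{b-u}$ and $y\notin I_{s+L}$. So (L) gives $|y-\gamma(u)|\ge u+L-CR^{3/4}$. As $R\ge L$, this contradicts~\eqref{short} when $L$ is large.
\end{proof}

Let $M=C_2L$, where the constant $C_2$ is fixed in the next lemma. Call a chain with times after $s$ an \emph{opening at time $s$} if:
\begin{itemize}
\item its first centre is in $S_s$, and none of its centres is in $W_s$;
\item its last centre $y$ is exposed at time $s$;
\item it has at most $M$ outbursts, all centred in $B(y,M)$.
\end{itemize}
Given $\F_s$, this depends on the times only through their order, and it does not depend on the last range. Let $A_s$ be the event that there is an opening at time $s$ with all its times in $(s,s+4L]$.

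\begin{lemma}\label{opening}
Let $\pi$ be the position of the lineage of a point of $S_\infty\setminus S_{3n}$. If $C_2$ and $L$ are large enough and $(\pi(s),s)$ is $K$-regular, then $A_s$ occurs.
\end{lemma}

\begin{proof}
We first show that, for $H\in\{L,2L\}$, the lineage has an outburst in $(s+H,s+2H]$. By (U), the point $z=\pi(s+H)$ is within $2\lambda H$ of $\pi(s)$. Let $s+H+u$ be the time of the next outburst of the lineage. It is centred at $z$ and infects a new point $z'$. By (U) for this single outburst, and by (L) for the process $Z$,
$$u-C(H+u)^{3/4}\le|z'-z|\le C(H+u)^{3/4}.$$
So $u\le H$ if $L$ is large.

Put $y=\pi(s+2L)$. The case $H=L$ shows that $y$ is first infected after time $s+L$. Since $|y-\pi(s)|\le4\lambda L$, Lemma~\ref{cone} shows that $y$ is exposed at time $s$. The case $H=2L$ shows that the lineage has its outburst at $y$ by time $s+4L$.

Take the part of the lineage from time $s$ up to this outburst. Its centres are in $S_\infty$, the first one is in $S_s$, and by (U) its length is at most $CL$. It is therefore an opening if $C_2$ is large.
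\end{proof}

\subsection{Estimate for the restart procedure}

Let $B_s$ be the event that the strong type leads at some integer time in $[s,s+2N]$.

\begin{lemma}\label{trial}
If $L$ is large enough, there is $\kappa>0$, depending on $L$ but not on $n$, such that $\P(B_s\mid\F_s)\ge\kappa\,\P(A_s\mid\F_s)$ for all integers $s\in[n,2n]$.
\end{lemma}

\begin{proof}
\emph{Speeding up an opening.}
Let $A'_s$ be the event that there is an opening at time $s$ that consists of extra outbursts, has its times in $(s,s+1]$, and ends with a large outburst.

Start from all outbursts in $(s,s+4L]$. Keep each one independently with probability $p=(\lambda-1)/(4\lambda L)$, resample the set $\Delta$ of each one independently with probability $1/2$, and map $(s,s+4L]$ affinely onto $(s,s+1]$. The result is independent of $\F_s$ and has the law of the extra outbursts in $(s,s+1]$. A given opening turns into one of the kind required by $A'_s$ if all its outbursts are kept, only the last is resampled, and the new one is large. Hence
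\begin{equation}\label{thin}
\P(A'_s\mid\F_s)\ge(p/2)^M\,\P(\rho\ge\rho_0)\,\P(A_s\mid\F_s).
\end{equation}

Now condition on $\F_s$ and on the extra outbursts in $(s,s+1]$, and suppose that $A'_s$ occurs. Choose one of the finitely many corresponding openings, and let $y$ be its last centre. All other outbursts still have their original law. It remains to bound from below the conditional probability of $B_s$.

Let $E_0$ be the event that no common outburst in $(s,s+1]$ has a range meeting $B(y,M)$. As $\E[\rho^d]<\infty$, its probability is at least some $c_L>0$. On $E_0$, the weak type does not grow in $B(y,M)$ during $(s,s+1]$, so all outbursts of the opening are strong. The last one covers the cell $Q_0$ of $y$, which is disjoint from $I_s$ by~\eqref{exposed}. Thus $Q_0\subset S_{s+1}$ on $E_0$.

\smallskip\noindent\emph{Running along the ray.}
Put $t_0=0$ and
$$h_k=\Big\lfloor\frac{\delta(t_k+L)}{4\lambda+4}\Big\rfloor,\qquad t_{k+1}=t_k+h_k,\qquad y_k=y+\sigma t_ke.$$
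Let $Q_k$ be the cell of $y_k$, and let $k^*$ be the last index with $t_{k^*}\le N$. Then $t_{k^*}\ge N/2$. Consider the events
\begin{align*}
E_1&=\{\forall k<k^*:\ (Q_k,s+1+t_k)\text{ is $h_k$-good}\},\\
E_2&=\{\forall k<k^*:\ I_{s+1+t_{k+1}}\cap B(y_k,2\lambda h_k)=\varnothing\}.
\end{align*}
The sequence $t_k+L$ grows geometrically. So~\eqref{good} gives $\P(E_1^c)\le1/4$ for large $L$.

For $E_2$, put $D_k=t_k+\delta(t_k+L)$. By~\eqref{exposed}, a cell $Q$ that meets $I_s$ is at distance $D\ge D_k-C$ from $y_k$. By the choice of $h_k$,
$$(1+t_{k+1})+2\lambda h_k\le t_k+\frac\delta2(t_k+L)\le\frac{1+\delta/2}{1+\delta}\,D_k.$$
So, for large $L$, the set $I^{Q,s}_{s+1+t_{k+1}}$ misses $B(y_k,2\lambda h_k)$ whenever $(Q,s)$ is $D$-good. Summing~\eqref{good} over the cells and over $k$,
$$\P(E_2^c)\le\sum_{k\ge0}\ \sum_{j\ge D_k/2}Cj^{d}\exp(-j^c)\le1/4$$
for large $L$.

The event $E_1$ is independent of $E_0$. Conditioning on $E_0$ only removes common outbursts, which favours $E_2$. Hence $\P(E_0\cap E_1\cap E_2)\ge c_L/2$.

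On this event, the process $J$ started from $Q_k$ at time $s+1+t_k$ covers $Q_{k+1}$ within time $h_k$, because $\sigma<\lambda$. Meanwhile it stays in $B(y_k,2\lambda h_k)$. By~\eqref{free} and induction, $Q_{k^*}$ is strong at time $a=s+1+t_{k^*}$. Its centre satisfies
$$|q_{k^*}|-a\ge2\delta\,t_{k^*}-\delta N/4-C\ge\delta N/2.$$
So $B_s$ occurs. Together with~\eqref{thin}, this proves the lemma.
\end{proof}

\subsection{Application of the restart lemma}

Fix $L$ so that Lemmas~\ref{cone}, \ref{opening} and~\ref{trial} hold. Suppose that $S_\infty\ne S_{3n}$ and that the event of Lemma~\ref{many} occurs. By Lemma~\ref{opening}, $A_s$ occurs for at least $n/2$ integers $s\in[n,2n]$. At least $n/(4N)$ of them lie in the same residue class modulo $2N$.

Both $A_s$ and $B_s$ belong to $\F_{s+2N}$. By Lemma~\ref{trial}, we can apply Lemma~\ref{restart} along each residue class. Therefore
$$\P\Big(S_\infty\ne S_{3n},\ \bigcap_{s=n}^{2n}B_s^c\Big)\le C\exp(-n^c)+2N(1+\kappa)^{-n/(4N)}.$$
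Since $n/N\ge n^{1/5}$ and $2n+2N\le3n$, Theorem~\ref{lead} follows. \qed

\section{About the order of the tail}

We have not tried to optimize the exponent $c$ in~\eqref{tail}. On the lattice it cannot exceed $1$ in general. Start from $W_0=\{0\}$ and $S_0=\{e_1\}$. When $k$ sites are infected, the next infection crosses a prescribed boundary edge with probability at least $1/(2d\lambda k)$. Ask the two types to take turns along the first axis, in opposite directions. This gives, for every integer $r\ge2$,
$$\P\big(\rad(W_\infty)\ge r,\ \rad(S_\infty)\ge r\big)\ge\prod_{k=2}^{2r+1}\frac1{2d\lambda k}\ge\exp(-Cr\log r).$$
We do not know whether the true decay is exponential.

Assumption $(R)$ enters only in Lemma~\ref{cone}, where it keeps a geodesic from turning gradually as it nears its endpoint. For a polyhedral norm, the estimates of Lemma~\ref{speeds} let the direction cross a whole face from one scale to the next. Removing $(R)$ from Theorem~\ref{lattice} therefore needs a further idea.

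\end{document}
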